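# Cyclotomic Hecke algebras and the cohomology of Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group in characteristic $p>0$, with an endomorphism $F$ some power of which is a Frobenius map. Lusztig's classification, completed by the multiplicity one theorem for spin groups [L4], reduces the irreducible representations of $G^F$ to the unipotent ones. It describes them through their multiplicities in the virtual representations of [DL]. These multiplicities are alternating sums. They do not tell us how the cohomology of a Deligne–Lusztig variety itself decomposes, or what its endomorphisms are.

Broué and Malle [BMa] predicted the answer for a variety attached to each integer $d\ge1$. Let $L$ be the centralizer of a Sylow $\Phi_d$-torus. Then $\mathcal W=N_{G^F}(L)/L^F$ is a complex reflection group. The conjecture says that the braid group of $\mathcal W$ acts on the cohomology of a suitable variety attached to $L$, and that this action identifies the algebra of all $G^F$-endomorphisms with a *cyclotomic Hecke algebra* of $\mathcal W$. This is a Hecke algebra whose parameters are roots of unity times powers of $q$, and which becomes the group algebra of $\mathcal W$ when $q$ is replaced by a primitive $d$-th root of unity. The varieties were specified by Broué and Michel [BMi] when $L$ is a torus, and by Digne and Michel [DM3] in general.

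The numerical consequences were checked case by case in [BMM]. The conjecture itself was known, wholly or in part, for Coxeter elements [L1], for the longest element and the full twist [L2], [BMi], [BDR], in rank two [DMR], and in some cases of classical type [DM2], [Du]. The recent categorical approach of [Ete] leaves $d$-Harish-Chandra theory open.

We prove the conjecture for all $G$, $F$ and $d$, with no condition on $p$ or $q$ (Theorem 6.3). Our coefficients are constant, so the theorem concerns the principal $\Phi_d$-series. We do not treat the other $d$-cuspidal pairs of [BMa], nor the further prediction that the Lefschetz trace is the canonical trace of the Hecke algebra.

Our varieties $X_v$ depend on an eigenvector $v$, and moving $v$ gives the braid group action. To count homomorphisms we cut a product $X_v\times X_{v'}$ into pieces according to relative position, as in [DL]. A certain Wronskian decreases whenever the relative position changes, and this leaves only $|\mathcal W|$ pieces that contribute. We then show that moving $v$ along straight segments gives a basis of the space of homomorphisms. The parameters are found by counting fixed points modulo two auxiliary primes.

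The description of periodic braids by a rotating eigenvector comes from [BMi], [HN]. The variety $X_v$ is a Frobenius-twisted space of Stokes data, and braid group actions on such spaces are familiar from isomonodromy [Bo], [BBMY]. The use of straight segments was suggested by the Picard–Lefschetz bases of [Gr].

**0.2. Notation.** We fix a prime $\ell\ne p$ and identify $\Lambda=\bar{\mathbf Q}_\ell$ with $\mathbf C$. We write $H^*_c(X)=\bigoplus_iH^i_c(X,\Lambda)$. All functors are derived, Tate twists are ignored, and $\mathbb D$ is Verdier duality. For a locally closed embedding $\iota$ of $X$, we call $\iota_!\Lambda$ and $\iota_*\Lambda$ the *$!$-extension* and the *$*$-extension* of $X$. An *even line* is a one-dimensional graded vector space concentrated in an even degree.

We write ${}^gP=gPg^{-1}$, and $G(P,P')$ for the $G$-orbit of a pair of parabolic subgroups. The variety of Borel subgroups is $\mathcal B$.

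## Contents

1. Preliminaries.
2. The varieties $X_v$.
3. Counting homomorphisms.
4. Braid operators.
5. Counting fixed points.
6. The endomorphism algebra.

## 1. Preliminaries

**1.1.** Let $T$ be an $F$-stable maximal torus, with Weyl group $W$ and cocharacter lattice $Y(T)$. On $V=Y(T)\otimes\mathbf R$ the map $F$ acts as $q\phi$, where $q>1$ is real and $\phi$ has finite order and normalizes $W$. Choose an inner product on $V$ invariant under $W$ and $\phi$, and extend it bilinearly to $V_{\mathbf C}$. We represent each root by the unit vector $\alpha$ such that the root is a positive multiple of $(\alpha,\cdot)$. Thus $s_\alpha\xi=\xi-2(\alpha,\xi)\alpha$.

For $\xi\in V$ let $P_\xi\supset T$ be the parabolic subgroup whose roots satisfy $(\alpha,\xi)\ge0$. We have $F(P_\xi)=P_{\phi\xi}$. The Borel subgroup attached to a chamber $C$ is denoted by $B_C$.

Fix a rational number $\nu>0$, and put $\tau=2\pi\nu$, $\zeta=\exp(i\tau)$. Let $E\subset V_{\mathbf C}$ be the $\zeta$-eigenspace of $\phi$. We choose $T$ so that no element of $W\phi$ has a $\zeta$-eigenspace of larger dimension.

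**1.2.** Let $L\supset T$ be the $F$-stable Levi subgroup whose roots are those orthogonal to $E$. Its Weyl group $W_L$ is the pointwise stabilizer of $E$. If $F$ is a Frobenius map and $\zeta$ has order $d$, then $L$ is the centralizer of a Sylow $\Phi_d$-torus. Let $E^0$ be the set of $v\in E$ which are orthogonal to no root outside $L$.

By the theorem of Lehrer and Springer [LS], the group $\mathcal W=N_W(E)/W_L$ acts on $E$ as a reflection group, and $E^0$ is the complement of its reflecting hyperplanes. Its braid group is $\mathfrak B=\pi_1(E^0/\mathcal W)$.

(a) *For $x\in W$, we have $\phi x\phi^{-1}\in W_LxW_L$ if and only if $x\in N_W(E)$.*

Suppose that $y\phi x=xy'\phi$ with $y,y'\in W_L$. Then $y\phi$ acts as $\zeta$ on both $E$ and $xE$, so $xE=E$ by maximality. Conversely, if $xE=E$ then $x^{-1}\phi x\phi^{-1}$ fixes $E$ pointwise. This proves (a).

In particular $\mathcal W=N_{G^F}(L)/L^F$. We regard $\mathcal W$ as a subset of $W_L\backslash W/W_L$.

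**1.3.** Let a connected group act transitively, with connected stabilizers, on varieties $O_0,\dots,O_m$. Let $\mathcal K_j$ be an equivariant complex on $O_{j-1}\times O_j$. Choose $o_j\in O_j$ and put
$$I_j=H^*_c(\{o_{j-1}\}\times O_j,\mathcal K_j),\qquad \mathcal O=\{o_0\}\times O_1\times\dots\times O_m,\qquad J=H^*_c(\mathcal O,\textstyle\bigotimes_j\mathcal K_j).$$

(a) *If some $I_j$ is zero, then $J=0$. If every $I_j$ is an even line, then so is $J$.*

Integrate out $O_m,O_{m-1},\dots$ in turn. At each stage we have an equivariant complex on some $O_j$. Its cohomology sheaves are constant, since the stabilizers are connected. Hence the stalk at the next stage is the abutment of a spectral sequence starting from $I_j$ tensored with the present stalk. This proves (a).

**1.4.** In 1.3, assume that the group is $G$, that each $O_j$ is an orbit of pairs of parabolic subgroups, and that $F(O_0)=O_m$. Put
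$$Z=\{(z_0,\dots,z_m)\in\textstyle\prod O_j;\ z_m=F(z_0)\},\qquad J'=H^*_c(Z,\textstyle\bigotimes_j\mathcal K_j)^{G^F}.$$

(a) *If $J=0$, then $J'=0$. If $J$ is an even line, then so is $J'$.*

Let $K$ be the stabilizer of $o_0$, and let
$$\hat Z=\{(z,g)\in\mathcal O\times G;\ z_m=g^{-1}F(g)F(o_0)\}.$$
The map $(z,g)\mapsto gz$ is a principal $K$-bundle $\hat Z\to Z$. The group $G^F$ acts freely on $\hat Z$ by left multiplication on $g$. By Lang's theorem, $\hat Z/G^F$ is a principal $F(K)$-bundle over $\mathcal O$. By equivariance, the two pull-backs of $\bigotimes\mathcal K_j$ to $\hat Z$ agree, compatibly with $G^F$.

Since $K$ is connected, we obtain two spectral sequences with the same abutment and with second terms
$$J'^{\,a}\otimes H^b_c(K),\qquad J^a\otimes H^b_c(F(K)).$$
The groups $K$ and $F(K)$ have the same cohomology. In each spectral sequence, the term with $a,b$ both maximal and the term with $a,b$ both minimal survive. Hence $J$ and $J'$ have the same extreme degrees, and the same dimensions in those degrees. This proves (a).

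## 2. The varieties $X_v$

**2.1.** For $v\in E^0$ and $\theta\in\mathbf R$ put
$$v(\theta)=\operatorname{Re}(\exp(i\theta)v),\qquad P_v(\theta)=P_{v(\theta)}.$$
Then $\ddot v(\theta)=-v(\theta)$ and $\phi v(\theta)=v(\theta+\tau)$. Hence $F(P_v(\theta))=P_v(\theta+\tau)$.

If $\alpha$ is a root outside $L$, the function $(\alpha,v(\theta))$ has simple zeros, spaced by $\pi$. These zeros, for all such $\alpha$, are the *singular* angles of $v$. The other angles are *regular*; for them $L$ is a Levi subgroup of $P_v(\theta)$.

**2.2.** A *subdivision* for $v$ is a discrete set $\Theta$ of regular angles such that $\Theta+\tau=\Theta$ and consecutive elements differ by at most $\pi$. Let $X_v$ be the set of families $(\mathbf P(\theta))_{\theta\in\Theta}$ of parabolic subgroups such that

(i) $(\mathbf P(\theta),\mathbf P(\theta'))\in G(P_v(\theta),P_v(\theta'))$ for consecutive $\theta,\theta'$;

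(ii) $\mathbf P(\theta+\tau)=F(\mathbf P(\theta))$.

Choose $\theta_0\in\Theta$. A family is determined by its values on $[\theta_0,\theta_0+\tau]$, so $X_v$ is a variety, with an action of $G^F$. Changing $\theta_0$ changes this variety by a universal homeomorphism, because moving $\theta_0$ through a whole period gives $F$. This does not affect the cohomology.

(a) *Enlarging $\Theta$ does not change $X_v$.*

Let $\theta_1<\theta_2<\theta_3\le\theta_1+\pi$ be regular, and put $P_j=P_v(\theta_j)$. Each root changes sign at most once between $\theta_1$ and $\theta_3$. Hence $P_2=(P_1\cap P_2)(P_2\cap P_3)$ and $P_1\cap P_3\subset P_2$. The first relation shows that the triples satisfying (i) form one $G$-orbit. The second shows that this orbit maps isomorphically onto $G(P_1,P_3)$. This proves (a).

So we may view a point of $X_v$ as a locally constant function on the set of all regular angles.

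If $\nu\le1/2$, one angle per period suffices. Then $X_v$ is the usual Deligne–Lusztig variety attached to $L\subset P_v(\theta_0)$. For $\nu=1/d$ the $X_v$ are the varieties of [BMi], [DM3] attached to $d$-th roots of the full twist (divided by the full twist of $L$).

**2.3.** A subdivision for $v$ is also one for every nearby $v'$, with the same parabolic subgroups. So $X_{v'}=X_v$, and by 2.2(a) this identification is independent of the subdivision. Hence a path in $E^0$ from $v$ to $v'$ gives a bijection $X_v\to X_{v'}$, composed of universal homeomorphisms and their inverses. It gives an isomorphism of graded $G^F$-modules between the cohomology groups, which depends only on the homotopy class of the path. We call these maps *transport* along the path.

For $x\in N_W(E)$ the varieties $X_{xv}$ and $X_v$ are equal by definition. So $\mathfrak B$ acts on $H^*_c(X_v)$. We compose paths from left to right and let them act by pull-back.

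Since $(\exp(it)v)(\theta)=v(\theta+t)$, transport along the rotation from $v$ to $\exp(it)v$ is the shift $\mathbf P\mapsto\mathbf P(\cdot+t)$.

**2.4.** Let $\theta_0<\dots<\theta_m=\theta_0+\tau$ be consecutive in $\Theta$. Let $\mathcal P_j$ be the conjugacy class of $P_j=P_v(\theta_j)$. Let $\Delta_j$ and $\nabla_j$ be the $!$-extension and the $*$-extension of $G(P_{j-1},P_j)$ in $\mathcal P_{j-1}\times\mathcal P_j$. The variety $X_v$ is locally closed in the projective variety
$$\mathcal Z_v=\{(\mathbf P_0,\dots,\mathbf P_m)\in\textstyle\prod\mathcal P_j;\ \mathbf P_m=F(\mathbf P_0)\}.$$

(a) *$X_v$ is smooth of pure dimension. Its $!$-extension and $*$-extension in $\mathcal Z_v$ are the restrictions of $\bigotimes\Delta_j$ and $\bigotimes\nabla_j$.*

Let $\Xi\subset\prod\mathcal P_j$ be defined by the conditions 2.2(i) alone. The pair formed by $\mathcal P_{j-1}\times\mathcal P_j$ and $G(P_{j-1},P_j)$ is locally trivial over $\mathcal P_{j-1}$. Hence $\Xi$ is smooth and irreducible, and by the Künneth formula its two extensions are $\bigotimes\Delta_j$ and $\bigotimes\nabla_j$.

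The action map $G\times\mathcal Z_v\to\prod\mathcal P_j$ is smooth. Indeed, it is the composite of
$$(g,z)\mapsto(gF(g)^{-1},gz)\in\{(y,z');\ z'_m=yF(z'_0)\},$$
which is a base change of the Lang map, with the smooth projection to $z'$. The inverse image of $\Xi$ is $G\times X_v$. Now (a) follows by smooth base change and restriction to $g=1$.

## 3. Counting homomorphisms

**3.1.** Let $v,v'\in E^0$. We put
$$\mathcal V=\mathcal V(v,v')=\operatorname{Hom}_{G^F}(H^*_c(X_v),H^*_c(X_{v'})),$$
where the homomorphisms need not preserve the degree.

Let $\theta$ be regular for $v$ and $v'$. Let $\mathcal P_\theta,\mathcal P'_\theta$ be the conjugacy classes of $P_v(\theta),P_{v'}(\theta)$. The $G$-orbits on $\mathcal P_\theta\times\mathcal P'_\theta$ are
$$O_\theta(x)=G(P_v(\theta),{}^xP_{v'}(\theta)),\qquad x\in W_L\backslash W/W_L.$$
Let $A,A'$ be the direct images with compact support of $\Lambda$ under the evaluation maps $X_v\to\mathcal P_\theta$, $X_{v'}\to\mathcal P'_\theta$. Verdier duality identifies $\mathcal V$ with the dual of
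$$H^*(\mathcal P_\theta\times\mathcal P'_\theta,\,A\boxtimes\mathbb DA')^{G^F}.$$

Let $Z$ be a closed $G$-stable subset of $\mathcal P_\theta\times\mathcal P'_\theta$. Let $\mathcal V_Z\subset\mathcal V$ consist of the linear forms which factor through restriction to $Z$, and put
$$I(Z)=\{x\in\mathcal W;\ O_\theta(x)\subset Z\}.$$
The aim of this section is to prove (a) and (b) below.

(a) *$\dim\mathcal V=|\mathcal W|$.*

(b) *Let $Z,Z',Z''$ be three such subsets, at angles which may differ but lie in an interval of length $<\tau$. If $I(Z)\cap I(Z')\subset I(Z'')$, then $\mathcal V_Z\cap\mathcal V_{Z'}\subset\mathcal V_{Z''}$.*

**3.2.** A sufficiently small rotation of $v$ changes neither $X_v$ nor the evaluation maps occurring in 3.1(b). So we may assume that $v$ and $v'$ have no singular angle in common. Choose a common subdivision with one period $\theta_0<\dots<\theta_m$ containing the given angles. We may arrange that each interval $[\theta_{j-1},\theta_j]$ contains at most one angle which is singular for $v$ or for $v'$.

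We use the notation of 2.4, with primes for $v'$, and write $O_j(x)=O_{\theta_j}(x)$. Put
$$\mathcal K_j=\Delta_j\boxtimes\nabla'_j,\qquad \mathcal Z=\mathcal Z_v\times\mathcal Z_{v'},\qquad\mathcal F=\textstyle\bigotimes_j\mathcal K_j|_{\mathcal Z}.$$
By 2.4(a), the direct image of $\mathcal F$ on $\mathcal P_j\times\mathcal P'_j$ is the complex $A\boxtimes\mathbb DA'$ for the angle $\theta_j$, up to a shift. So $\mathcal V$ is dual to $H^*(\mathcal Z,\mathcal F)^{G^F}$.

For double cosets $x,y$ let $I_j(x,y)=H^*_c(\{z\}\times O_j(y),\mathcal K_j)$, where $z\in O_{j-1}(x)$.

**3.3.** For $x\in W$ consider the Wronskian
$$\omega(x)=(\dot v(t),xv'(t))-(v(t),x\dot v'(t)).$$
It is independent of $t$, because $\ddot v=-v$ and $\ddot v'=-v'$. It depends only on $W_LxW_L$. Replacing $t$ by $t+\tau$, we see that

(a) $\omega(\phi x\phi^{-1})=\omega(x)$.

If $\beta$ is a root with $(\beta,v'(t))=0$ and $\alpha=x\beta$, the formula for $s_\alpha$ gives

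(b) $\omega(s_\alpha x)-\omega(x)=2(\alpha,v(t))\,(\beta,\dot v'(t))$.

**3.4.** The main point is the following statement.

(a) *If $I_j(x,y)\ne0$, then either $y=x$ as double cosets or $\omega(y)<\omega(x)$. If $x\in\mathcal W$, then $I_j(x,x)$ is an even line.*

This is clear if $[\theta_{j-1},\theta_j]$ contains no singular angle. Suppose first that it contains a singular angle $t$ of $v'$. Then $P_{j-1}=P_j=P_v(t)$. Let $\Gamma_0$ be the set of $\mathbf P'$ such that $({}^xP'_{j-1},\mathbf P')\in G(P'_{j-1},P'_j)$. Then $I_j(x,y)$ is the compactly supported cohomology of the $P_j$-orbit of ${}^yP'_j$, with coefficients in the $*$-extension of $\Gamma_0$. We treat the $!$-extension of $\Gamma_0$ at the same time.

Choose a Borel subgroup $B_L\supset T$ of $L$. Let $U'_j$ be the unipotent radical of $P'_j$. Choose a minimal gallery of chambers $C_0,\dots,C_k$ with $B_{C_0}=B_LU'_{j-1}$ and $B_{C_k}=B_LU'_j$. Let $\beta_i$ be the root which is negative on $C_{i-1}$ and positive on $C_i$. It lies outside $L$, and
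$$(\beta_i,v'(t))=0,\qquad(\beta_i,\dot v'(t))>0.$$

Let $\Gamma\subset\mathcal B^k$ consist of all $(\mathbf B_1,\dots,\mathbf B_k)$ with $(\mathbf B_{i-1},\mathbf B_i)\in G(B_{C_{i-1}},B_{C_i})$, where $\mathbf B_0=B_{xC_0}$. The proper map $\mathcal B^k\to\mathcal P'_j$ defined by $\mathbf B_k$ sends $\Gamma$ isomorphically onto $\Gamma_0$. So it sends each of the two extensions of $\Gamma$ to the corresponding extension of $\Gamma_0$. As in 2.4, each extension of $\Gamma$ is the tensor product of the corresponding extensions of the orbits $G(B_{C_{i-1}},B_{C_i})$.

Choose a chamber $C$ with $B_C\subset P_j$. We cut $\mathcal B^k$ into pieces by the conditions that $\mathbf B_i$ lies in the $B_C$-orbit of $B_{x_iC_i}$. Here $x_1,\dots,x_k\in W$, and we put $x_0=x$. The pieces which lie over the $P_j$-orbit of ${}^yP'_j$ are those with $x_k\in W_LyW_L$. We apply 1.3(a) to each piece, with the group $B_C$.

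Consider the $i$-th step, and put $\alpha=x_{i-1}\beta_i$. Fix $\mathbf B_{i-1}=o$, where $o=B_{x_{i-1}C_{i-1}}$. The complex is supported on the projective line through $o$ and $o'=B_{x_{i-1}C_i}$, and it is the extension of $\mathbf P^1-\{o\}$. This line meets two $B_C$-orbits: that of $o'$, for which $x_i=x_{i-1}$, and that of $o$, for which $x_i=s_\alpha x_{i-1}$. The intersections are as follows.

| | $x_i=x_{i-1}$ | $x_i=s_\alpha x_{i-1}$ |
|---|---|---|
| $\alpha>0$ on $C$ | $\{o'\}$ | $\mathbf P^1-\{o'\}$ |
| $\alpha<0$ on $C$ | $\mathbf P^1-\{o\}$ | $\{o\}$ |

In the first column the cohomology is an even line. In the second column, the $*$-extension has no compactly supported cohomology on $\mathbf P^1-\{o'\}$, since this cohomology is dual to $H^*(\mathbf A^1,\iota_!\Lambda)=0$ for $\iota:\mathbf A^1-\{0\}\to\mathbf A^1$. The $!$-extension has zero stalk at $o$.

So for the $*$-extension a step with $x_i\ne x_{i-1}$ can contribute only if $\alpha<0$ on $C$. If $\alpha$ is a root of $L$, this step does not change the double coset. Otherwise $(\alpha,v(t))<0$, because $t$ is regular for $v$, and $\omega(x_i)<\omega(x_{i-1})$ by 3.3(b). This proves the first assertion of (a).

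If $x\in N_W(E)$, then no $x\beta_i$ is a root of $L$. So the first step with $x_i\ne x_{i-1}$ strictly lowers $\omega$, and no later step can raise it. Thus only the piece with all $x_i=x$ contributes to $I_j(x,x)$, and it gives an even line.

For the $!$-extension the same argument applies, except that $\omega$ increases.

Finally, suppose that the singular angle belongs to $v$. We exchange $v$ with $v'$ and $x$ with $x^{-1}$. This changes the sign of $\omega$ and puts us in the case of the $!$-extension. This proves (a).

**3.5. Proof of 3.1(a),(b).** We cut $\mathcal Z$ into strata by requiring that the $j$-th component lie in $O_j(x_j)$ for $0\le j\le m$. Since $F(O_0(x))=O_m(\phi x\phi^{-1})$, a nonempty stratum has $x_m=\phi x_0\phi^{-1}$ as double cosets. Hence $\omega(x_m)=\omega(x_0)$ by 3.3(a).

Suppose that the $G^F$-invariant part of the compactly supported cohomology of $\mathcal F$ on a stratum is nonzero. By 1.3(a) and 1.4(a), every $I_j(x_{j-1},x_j)$ is nonzero. By 3.4(a), all the $x_j$ are equal to one double coset $x$. By 1.2(a), $x\in\mathcal W$. Conversely, for $x\in\mathcal W$ the stratum $(x,\dots,x)$ gives an even line, by 3.4(a), 1.3(a) and 1.4(a).

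For a locally closed union $S$ of strata, let $I(S)$ be the set of $x\in\mathcal W$ such that $S$ contains the stratum $(x,\dots,x)$. It follows that $H^*_c(S,\mathcal F)^{G^F}$ is concentrated in even degrees and has dimension $|I(S)|$. Taking $S=\mathcal Z$ gives 3.1(a).

For closed $S$, define $\mathcal V_S$ as in 3.1. By parity, restriction to $S$ is surjective on invariants, so $\dim\mathcal V_S=|I(S)|$. By parity and the Mayer–Vietoris sequence, $\mathcal V_S\cap\mathcal V_{S'}=\mathcal V_{S\cap S'}$.

Let $S,S',S''$ be the inverse images in $\mathcal Z$ of $Z,Z',Z''$. By proper base change $\mathcal V_S=\mathcal V_Z$, and clearly $I(S)=I(Z)$; the same holds for the other two. Under the hypothesis of 3.1(b) we have $I(S\cap S')=I(S\cap S'\cap S'')$. Therefore
$$\mathcal V_S\cap\mathcal V_{S'}=\mathcal V_{S\cap S'}=\mathcal V_{S\cap S'\cap S''}\subset\mathcal V_{S''}.$$
This proves 3.1(b).

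## 4. Braid operators

**4.1.** Let $x\in\mathcal W$, let $Z$ be the closure of $O_\theta(x)$, and let $\partial Z=Z-O_\theta(x)$. We say that $D\in\mathcal V(v,v')$ has *leading term $x$ at $\theta$* if $D\in\mathcal V_Z$ and $D\notin\mathcal V_{\partial Z}$.

Fix $v\in E^0$ for which the angle $0$ is regular. The roots $\alpha$ outside $L$ define real hyperplanes $\{z\in E;\ (\alpha,\operatorname{Re}z)=0\}$, which we call *walls*. We say that $v'$ is *general* if it lies on no wall, the segment $v_t=(1-t)v+tv'$ ($0\le t\le1$) lies in $E^0$, and no point of this segment lies on two distinct walls. The general $v'$ contain a dense open subset of $E$.

(a) *If $v'$ is general, the transport $D_1\in\mathcal V(v,v')$ along the segment has leading term $1$ at the angle $0$.*

Let $D_t\in\mathcal V(v,v_t)$ be the transport along part of the segment. We prove the assertion for every $t$ such that $v_t$ lies on no wall.

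For $t=0$, the orbit $O_0(1)$ is the diagonal and $D_0$ is the identity, which is nonzero by 3.1(a). The corresponding linear form is the duality pairing between $H^*(A)$ and $H^*(\mathbb DA)$. By definition this pairing factors through restriction to the diagonal. So the assertion holds for $t=0$.

While $v_t$ meets no wall, the variety $X_{v_t}$, its evaluation map at $0$ and the orbit $O_0(1)$ do not change. It remains to cross a wall, say at the point $z$ of the segment.

The wall cuts a small ball around $z$ into two halves. Since $z\in E^0$, the points $\exp(\pm i\epsilon)z$ lie in different halves for small $\epsilon>0$. Write $\{\theta^-,\theta^+\}=\{\epsilon,-\epsilon\}$, where $\exp(i\theta^-)z$ lies in the half through which the segment enters. By 2.3, transport from $z$ to $\exp(i\theta^\pm)z$ turns evaluation at $\theta^\pm$ into evaluation at $0$. On $X_v$, the evaluations at $\theta^\pm$ and at $0$ agree. So it is enough to prove:

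(b) *If $D\in\mathcal V(v,z)$ has leading term $1$ at $\theta^-$, then it has leading term $1$ at $\theta^+$.*

Put $P=P_v(0)$, $P^\pm=P_z(\theta^\pm)$ and $Q=P_z(0)$. Thus $P^\pm\subset Q$. Let $M\supset T$ be the Levi subgroup of $Q$. If $\alpha$ is a root of $M$ outside $L$, the function $(\alpha,\operatorname{Re}v_t)$ is affine in $t$ and vanishes at $z$. So it has opposite signs at $t=0$ and just after $z$. Hence $P\cap M$ and $P^+\cap M$ are opposite parabolic subgroups of $M$.

It follows that $G(P,P^+)$ is dense in the inverse image of $G(P,Q)$. Its closure $Z^+$ is therefore the whole inverse image of the closure of $G(P,Q)$. Let $Z^-$ be the closure of $G(P,P^-)$. For any $x$, the orbits $O_{\theta^-}(x)$ and $O_{\theta^+}(x)$ have the same image $G(P,{}^xQ)$. Hence
$$I(Z^-)\subset I(Z^+).$$
By 3.1(b), $D\in\mathcal V_{Z^+}$. We also have
$$I(Z^-)\cap I(\partial Z^+)\subset I(Z^-)-\{1\}=I(\partial Z^-).$$
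If $D$ belonged to $\mathcal V_{\partial Z^+}$, then by 3.1(b) it would belong to $\mathcal V_{\partial Z^-}$, contrary to the hypothesis. This proves (b) and (a).

**4.2.** We deduce:

(a) *The homomorphism $\Lambda[\mathfrak B]\to\operatorname{End}_{G^F}(H^*_c(X_v))$ is surjective, and its target has dimension $|\mathcal W|$. No irreducible representation of $G^F$ occurs in two different degrees of $H^*_c(X_v)$.*

Since $E^0$ is connected, we may assume that $0$ is regular for $v$. Choose $v'$ such that $xv'$ is general for every $x\in\mathcal W$. Let $D^x$ be the transport along the segment from $v$ to $xv'$. Since $X_{xv'}=X_{v'}$, we have $D^x\in\mathcal V(v,v')$. By 4.1(a), $D^x$ has leading term $x$ at $0$.

Suppose that there is a nontrivial linear relation among the $D^x$. Among the $x$ which occur in it, choose one with $\dim O_0(x)$ maximal. Let $Z$ be the closure of $O_0(x)$, and let $Z'$ be the union of the closures of the other orbits which occur. Then $x\notin I(Z')$ and $D^x\in\mathcal V_Z\cap\mathcal V_{Z'}$. By 3.1(b), $D^x\in\mathcal V_{\partial Z}$, a contradiction.

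By 3.1(a), the $D^x$ therefore form a basis of $\mathcal V(v,v')$. The operators $(D^1)^{-1}D^x$ come from $\mathfrak B$ and form a basis of $\mathcal V(v,v)$. They preserve the degree, so every $G^F$-endomorphism does. This proves (a).

## 5. Counting fixed points

**5.1.** Let $N$ and $N_L$ be the numbers of positive roots of $G$ and $L$. For a unipotent representation $\rho$ of $G^F$, let $a_\rho$ and $A_\rho$ be the valuation and the degree of its degree polynomial. Put
$$f_\rho=2N-2N_L-a_\rho-A_\rho .$$
Let $\delta_0\ge1$ be minimal such that $F^{\delta_0}$ is a Frobenius map acting trivially on the Dynkin diagram. Let $\phi_0$ be the automorphism of the Coxeter group $W$ induced by $F$. Let $T_y$ be the standard basis of the Iwahori–Hecke algebra with parameter $\mathbf q$.

We use the following formula ([DM1, III], [L3], [DMR, §3.3]). For $g\in G^F$ and a positive multiple $b$ of $\delta_0$, the number of fixed points of $gF^b$ on the Deligne–Lusztig variety $X(y)$ is $\Sigma(T_y)$, where
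$$\Sigma(h)=\sum_\rho\rho(g)\lambda_\rho^{b/\delta_0}\sum_\chi\langle\rho,R_\chi\rangle\operatorname{tr}(h\phi_0,\chi)\big|_{\mathbf q=q^b}.$$
Here $\rho$ runs over the unipotent representations, and $\lambda_\rho$ is a root of unity whose order is bounded independently of $q$. Also, $\chi$ runs over the $\phi_0$-stable irreducible representations of the Hecke algebra, each extended to $\phi_0$, and $R_\chi$ is the corresponding almost character. If $\langle\rho,R_\chi\rangle\ne0$, then $T_{w_0}^2$ acts on $\chi$ as $\mathbf q^{2N-a_\rho-A_\rho}$.

(a) *Any irreducible $\rho$ in $H^*_c(X_v)$ is unipotent. The only eigenvalue of $F^{\delta_0}$ on the $\rho$-isotypic part is $\lambda_\rho q^{\delta_0\nu f_\rho}$.*

The argument is that of [BMi], [DM3]. In 2.4, let $U_j$ be the unipotent radical of $P_j$, and choose a Borel subgroup $B_L$ of $L$. Let $y_j$ be the relative position of $B_LU_{j-1}$ and $B_LU_j$, and put $h=T_{y_1}\cdots T_{y_m}$. Let $W_J$ be the standard parabolic subgroup corresponding to $P_0$, with longest element $w_J$. Let $\varepsilon_J$ be the idempotent of the index representation of its Hecke algebra. It commutes with $h\phi_0$.

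Given a point of $X_v$, a Borel subgroup of $\mathbf P_0$ determines Borel subgroups of the $\mathbf P_j$ in the successive positions $y_j$. Counting these sequences shows that $gF^b$ has $\Sigma(\varepsilon_Jh)$ fixed points on $X_v$.

Over an interval of length $\pi$ the lengths of the $y_j$ add up, and a half turn carries $B_LU_0$ to $B_LU_0^-$, where $U_0^-$ is opposite to $U_0$. So a full turn contributes $T_{w_0}^2T_{w_J}^{-2}$. If $\phi^\delta=1$, we obtain
$$(h\phi_0)^\delta=(T_{w_0}^2T_{w_J}^{-2})^{\nu\delta}.$$
Now $T_{w_J}^2\varepsilon_J=\mathbf q^{2N_L}\varepsilon_J$. So when $\langle\rho,R_\chi\rangle\ne0$, the trace of $\varepsilon_Jh\phi_0$ on $\chi$ is a constant times $\mathbf q^{\nu f_\rho}$. By 4.2(a), each $\rho$ occurs in at most one degree. Hence (a) follows from Grothendieck's trace formula for all the maps $gF^b$.

**5.2.** *In the rest of this section we assume that $\mathcal W$ has exactly one reflecting hyperplane.* All roots vanish on this hyperplane. The group $\mathcal W$ is cyclic, of order $e$ say, and is generated by a reflection $s$ of determinant $\exp(2\pi i/e)$. Choose $v\in E^0$ with $sv=\exp(2\pi i/e)v$, whose coordinates in a basis of $Y(T)$ are algebraic integers.

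The group $\mathfrak B$ is generated by the braid reflection $\mathbf s$ given by rotating $v$ through $2\pi/e$. By 2.3 it acts as $\sigma^*$, where $\sigma:X_v\to X_v$ is the morphism $\mathbf P\mapsto\mathbf P(\cdot+2\pi/e)$.

By 4.2(a), the endomorphism algebra of $H^*_c(X_v)$ is generated by $\sigma^*$ and has dimension $e$. So $H^*_c(X_v)$ is the direct sum of $e$ distinct irreducible representations $\rho$, on which $\mathbf s$ acts by distinct scalars $u_\rho$. Put
$$\kappa=q^{1/e}\exp(i\tau/e),\qquad u_\rho=\eta_\rho\kappa^{f_\rho}.$$
We shall prove:

(a) *The map $\rho\mapsto\eta_\rho$ is a bijection onto the set of $e$-th roots of unity.*

**5.3.** Choose a multiple $\delta$ of $\delta_0$ such that $\phi^\delta=1$ and $\lambda_\rho^{\delta/\delta_0}=1$, for $F$ and for all its powers. Then $\nu\delta$ is an integer.

Let $n\equiv1\bmod\delta$. Replacing $(F,\nu)$ by $(F^n,n\nu)$ does not change $\phi$, $\zeta$, $E$, $L$ or $v$. It replaces $\kappa$ by $\kappa^n$. Let $X^{(n)}$ be the resulting variety, so that $X^{(1)}=X_v$. Write the eigenvalues of $\sigma^*$ on its cohomology as
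$$u_k^{(n)}=\eta_k^{(n)}\kappa^{nf_k^{(n)}}\qquad(1\le k\le e),$$
where the $f_k^{(n)}$ are the integers $f_\rho$ of the constituents. Note that $|f_k^{(n)}|\le2N$.

On $X^{(n)}$ we have $\sigma^{en\nu\delta}=F^{n\delta}$. By 5.1(a), $\eta_k^{(n)}$ is therefore a root of unity of order dividing $en\nu\delta^2$.

We use Fujiwara's theorem [Fu, 5.4.5]: if a finite endomorphism of a variety commutes with a Frobenius map, then its product with any large power of the Frobenius map satisfies the Lefschetz fixed point formula on $H^*_c$. Let $M_n(j)$ be the number of fixed points of $\sigma^j$ on $X^{(n)}$. The theorem gives, for all large $j$,

(a) $M_n(j)=\sum_kc_k^{(n)}(u_k^{(n)})^j$,

where $c_k^{(n)}$ is the dimension of the $k$-th constituent, up to sign.

We shall also use the linear independence of geometric sequences. Suppose that $\sum c_ku_k^j=\sum c'_ku_k'^{\,j}$ in some field for all large $j$, where the $c_k$ are nonzero and the $u_k$ are distinct and nonzero. Then every $u_k$ is one of the $u'_k$.

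Let $\mathbf K$ be a number field containing $\kappa$ and the $\delta$-th roots of unity. *From now on $n$ is a sufficiently large prime which splits completely in $\mathbf K$.* In particular $n\equiv1\bmod\delta$.

**5.4.** We first prove 5.2(a) for $F^n$:

(a) *The $\eta_k^{(n)}$ are the distinct $e$-th roots of unity.*

All conjugates of the algebraic integer $\kappa$ have absolute value $q^{1/e}>1$. So $1+\kappa+\dots+\kappa^{n-1}$ is not a unit. Let $\mathfrak r$ be a maximal ideal of the ring of algebraic integers which contains it, with residue characteristic $r$.

If $\kappa\equiv1\bmod\mathfrak r$, then $r=n$ divides the norm of $\kappa-1$, which is impossible for large $n$. So $\kappa$ has order $n$ modulo $\mathfrak r$. Hence $r\ne n$, $r\neq p$ and $r^{[\mathbf K:\mathbf Q]}>n$. Thus $r$ is as large as we wish.

We have $F^nv=\kappa^{ne}v\equiv v\bmod\mathfrak r$. Consider the subspace of $Y(T)/rY(T)$ which is fixed by $F^n$ and killed by the roots of $L$. After extension of scalars it contains the reduction of $v$. So for large $r$ it is contained in the kernel of no other root, and it contains a vector outside all these kernels. This vector gives an element $t\in T^{F^n}$ of order $r$ whose connected centralizer is $L$.

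We determine the fixed points of $t$ on $X^{(n)}$. Let $\mathbf P$ be one, and let $\theta,\theta'$ be consecutive in a subdivision. The element $t$ lies in a maximal torus of the connected group $\mathbf P(\theta)\cap\mathbf P(\theta')$, and this torus lies in $L$. Hence
$$(\mathbf P(\theta),\mathbf P(\theta'))={}^{lx}(P_v(\theta),P_v(\theta'))$$
for some $l\in L$ and $x\in W$. By the Bruhat decomposition, each of $\mathbf P(\theta)$ and $\mathbf P(\theta')$ determines $W_LxW_L$. So this double coset is independent of $\theta$. By 2.2(ii) it contains $\phi x\phi^{-1}$, so $x\in N_W(E)$ by 1.2(a). Thus $\mathbf P=P_{xv}(\cdot)$.

The fixed points of $t$ are therefore the $e$ points $P_{xv}(\cdot)$ with $x\in\mathcal W$, and $\sigma$ permutes them cyclically. Since $t$ commutes with $\sigma$, it follows that
$$M_n(j)\equiv\sum_{\eta^e=1}\eta^j\mod r .$$
Now $u_k^{(n)}\equiv\eta_k^{(n)}\bmod\mathfrak r$. By 5.3(a) and linear independence, every $e$-th root of unity is congruent to some $\eta_k^{(n)}$. All these roots of unity have order prime to $r$, so the congruences are equalities. This proves (a).

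**5.5. Proof of 5.2(a).** The map which sends $\mathbf P$ to $\theta\mapsto F(\mathbf P(\theta-\tau))$ is a permutation of $X^{(n)}$ of order dividing $n$. It commutes with $\sigma$, and its fixed point set is $X^{(1)}$. Hence
$$M_1(j)\equiv M_n(j)\mod n.$$

Let $\mathfrak n$ be a maximal ideal over $n$. Since $n$ splits completely in $\mathbf K$, we have $\kappa^n\equiv\kappa\bmod\mathfrak n$. Since $n$ is large, the numbers $\dim\rho$, $u_\rho$ and $u_\rho-u_{\rho'}$ ($\rho\ne\rho'$) are nonzero modulo $\mathfrak n$. By 5.3(a) and linear independence, there is an injection $\rho\mapsto k$ such that
$$\eta_\rho\kappa^{f_\rho}\equiv\eta_k^{(n)}\kappa^{f_k^{(n)}}\mod\mathfrak n .$$
By 5.4(a), the right hand sides lie in a finite set which is independent of $n$. So for large $n$ these congruences are equalities. Comparing absolute values gives $f_\rho=f_k^{(n)}$, and hence $\eta_\rho=\eta_k^{(n)}$. Now 5.2(a) follows from 5.4(a).

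## 6. The endomorphism algebra

**6.1.** We return to the general case. Let $H$ be a reflecting hyperplane of $\mathcal W$. Let $M=M_H$ be the $F$-stable Levi subgroup containing $T$ whose roots are those orthogonal to $H$. The preceding constructions apply to $M$, with the same $E$ and $L$; we mark them with a superscript $M$. The reflection group of $M$ is the pointwise stabilizer of $H$ in $\mathcal W$. It is cyclic, of order $e_H$ say, and $H$ is its only hyperplane.

Let $\mathcal E_H$ be the set of the $e_H$ irreducible constituents of $H^*_c(X^M_u)$, where $u\in E-H$. By 5.2(a), the braid reflection acts on $\rho\in\mathcal E_H$ by
$$u_{H,\rho}=\eta_{H,\rho}\,(\zeta q)^{m_{H,\rho}},\qquad m_{H,\rho}=\frac{2N_M-2N_L-a_\rho-A_\rho}{e_H}.$$
Here $(\zeta q)^m$ means $\exp(i\tau m)q^m$, and the $\eta_{H,\rho}$ run through the $e_H$-th roots of unity. Let $\mathbf s_H\in\mathfrak B$ be a braid reflection around $H$.

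(a) *On $H^*_c(X_v)$ we have $\prod_{\rho\in\mathcal E_H}(\mathbf s_H-u_{H,\rho})=0$.*

This is a form of the transitivity of Deligne–Lusztig induction (compare [DMR], [DM3]). Choose $h\in H$ orthogonal to no root outside $M$. Let $u\ne0$ be a small vector in the line of $E$ on which the reflections around $H$ act nontrivially. Up to conjugacy, $\mathbf s_H$ is given by the path $h+\exp(it)u$, $0\le t\le2\pi/e_H$.

Choose a discrete $\tau$-periodic set $\Theta_0$, with gaps $<\pi$, such that $M$ is a Levi subgroup of $P_{h(\theta)}$ for $\theta\in\Theta_0$. Let $U_\theta$ be the unipotent radical of $P_{h(\theta)}$. Let $\mathcal Y$ be the variety of families $(g_\theta U_\theta)_{\theta\in\Theta_0}$ such that
$$g_\theta^{-1}g_{\theta'}\in U_\theta U_{\theta'}\ \text{ for consecutive }\theta,\theta',\qquad g_{\theta+\tau}U_{\theta+\tau}=F(g_\theta U_\theta).$$
It carries commuting actions of $G^F$ and $M^F$.

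Fix small intervals around the points of $\Theta_0$, and use subdivisions contained in these intervals and meeting each of them. Take $u$ so small that
$$P_{h+u'}(\theta_1)=P^M_{u'}(\theta_1)U_\theta$$
for all $u'=\exp(it)u$ and all $\theta_1$ in the interval around $\theta$. We obtain a map
$$\mathcal Y\times X^M_{u'}\to X_{h+u'},\qquad((g_\theta U_\theta),\mathbf Q)\mapsto\mathbf P,\qquad \mathbf P(\theta_1)={}^{g_\theta}(\mathbf Q(\theta_1)U_\theta).$$

This map is a principal $M^F$-bundle. Indeed, given $\mathbf P$, enlarge each $\mathbf P(\theta_1)$ to a conjugate of $MU_\theta$, and write this conjugate as ${}^{g_\theta}(MU_\theta)$. Once one coset $g_\theta U_\theta$ is chosen, the first condition defining $\mathcal Y$ determines all the others. The second condition is then a Lang equation in $M$ for the initial choice. Finally $\mathbf Q$ is determined by the displayed formula. It satisfies 2.2(i), because the common normalizer of $MU_\theta$ and $MU_{\theta'}$ is $M(U_\theta\cap U_{\theta'})$.

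Hence
$$H^*_c(X_{h+u'})=H^*_c(\mathcal Y)\otimes_{\Lambda M^F}H^*_c(X^M_{u'}).$$
The map above is compatible with enlarging the subdivision, and so with transport along $t\mapsto\exp(it)u$. Thus $\mathbf s_H$ acts through the second factor, as the braid reflection for $M$. This proves (a).

**6.2.** Let $\mathcal H$ be the quotient of $\Lambda[\mathfrak B]$ by the relations
$$\prod_{\rho\in\mathcal E_H}\bigl(\mathbf s_H-\eta_{H,\rho}(\zeta q)^{m_{H,\rho}}\bigr)=0,$$
one for each $\mathcal W$-orbit of reflecting hyperplanes. If the powers of $\zeta q$ are replaced by $1$, the relations become $\mathbf s_H^{e_H}=1$, which define the group algebra of $\mathcal W$. Thus $\mathcal H$ is a cyclotomic Hecke algebra in the sense of [BMa].

For any nonzero complex parameters, a Hecke algebra of $\mathcal W$ has dimension $|\mathcal W|$. This was conjectured in [BMR] and is now a theorem, due to several authors; see [Eti].

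**Theorem 6.3.** *Let $G$ be connected reductive, let $F$ be an endomorphism of $G$ some power of which is a Frobenius map, and let $\nu>0$ be rational. Let $v\in E^0$.*

(a) *The action of the braid group $\mathfrak B$ induces an isomorphism of algebras*
$$\mathcal H\ \xrightarrow{\ \sim\ }\ \operatorname{End}_{G^F}\Bigl(\bigoplus_iH^i_c(X_v,\bar{\mathbf Q}_\ell)\Bigr).$$

(b) *The algebra $\mathcal H$ is semisimple. As a module over $G^F$ and $\mathcal H$,*
$$H^*_c(X_v)=\bigoplus_{\chi\in\operatorname{Irr}\mathcal H}\rho_\chi\otimes\chi,$$
*where the $\rho_\chi$ are distinct unipotent representations, each occurring in exactly one degree.*

By 6.1(a), the action of $\Lambda[\mathfrak B]$ factors through $\mathcal H$. By 4.2(a), it maps $\mathcal H$ onto the endomorphism algebra, which has dimension $|\mathcal W|$. By 6.2, $\mathcal H$ has the same dimension. This proves (a). Now (b) follows from (a), 4.2(a) and 5.1(a). The theorem is proved.

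**6.4.** The exponents $m_{H,\rho}$ are explicit. If $\zeta^{\delta_0}$ has order $e_H$, where $\delta_0$ is taken for $M_H$, then 5.1(a) also determines each $\eta_{H,\rho}$. In the other cases we have shown that every $e_H$-th root of unity occurs exactly once, without saying which one belongs to which $\rho$.

As an example, let $G$ be of type $E_8$ and let $\nu=1/4$. Then $X_v$ has dimension $60$, and $\mathcal W$ is the reflection group $G_{31}$, of order $46080$. Each $M_H$ has type $A_1\times A_1$, with the factors exchanged by $F$. Its variety is the projective line with the $\mathbf F_{q^2}$-rational points removed, and $\mathbf s_H$ acts on it as $F^2$. So for every $q$, the endomorphism algebra of $H^*_c(X_v)$ is the Hecke algebra of $G_{31}$ with the relation $(\mathbf s-1)(\mathbf s-q^2)=0$.
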